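# Synthesis of Computable Polyregular Functions of Infinite Words

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polyregular functions of infinite words are specified by MSO interpretations whose output has order type $\omega$. Such a specification may inspect the whole future of its input, so it need not be computable. Dave, Filiot, Krishna and Lhote decided computability for regular functions and left the polyregular case open. We prove that continuity, uniform continuity and equivalence are decidable for polyregular functions of infinite words. One can therefore decide whether such a function is computable, or uniformly computable, and synthesise a Turing machine when it is. The proof reduces these problems to finitely many families of inputs with integer parameters, and then to identities between nested products in a free group, which we show to be decidable.

## 1. Introduction

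A specification of a function on streams can refer to the entire input. An implementation must commit to each output letter after reading a finite prefix. The synthesis problem asks whether a given specification has an implementation, and for one to be built.

Dave, Filiot, Krishna and Lhote [DFKL22] solved this problem for regular functions, which are the MSO transductions of infinite words. They showed that computability coincides with continuity for every function that effectively preserves regular languages under inverse image, and that continuity of regular functions is PSpace-complete. Their paper closes by asking about polyregular functions, in which an output position is a tuple of input positions. We answer that question.

### 1.1. Examples

The function $a_1a_2a_3\cdots\mapsto a_1\#a_1a_2\#a_1a_2a_3\#\cdots$ is polyregular and computable, but not regular.

The word $ab\,a^2b\,a^3b\cdots$ can be generated by producing one factor $a^ib$ per input position. It can also be generated by producing one factor per pair of positions. A specification may choose between these methods according to whether its input has infinitely many $a$'s. The resulting function is constant, but to recognise its continuity one must compare two computations that drift apart at a polynomial rate.

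The procedure of [DFKL22] searches for a mismatch between two partial outputs. For polyregular functions, the existence of a mismatch is undecidable. Indeed, let $p,q$ be polynomials with natural coefficients in the letter counts of a word. Then $a^pb$ and $a^q$ mismatch exactly when $p<q$, which encodes Hilbert's tenth problem. A decision procedure has to use the fact that the outputs it compares are complete.

### 1.2. Contributions

**Theorem 1.1.** *Given a polyregular function of infinite words, one can decide whether it is continuous and whether it is uniformly continuous. These properties are equivalent to computability and uniform computability respectively, and in the positive case a Turing machine can be constructed.*

**Theorem 1.2.** *Equivalence of polyregular functions of infinite words is decidable.*

Section 3 reduces the first theorem to the second. Section 4 decides identities between nested products with polynomial bounds in a free group. Section 5 shows that equality of two parametrised infinite words is always witnessed by finitely many such identities. Section 6 computes a finite family of parametrised inputs that suffices to test equivalence. We obtain no complexity bound.

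### 1.3. Related work

Polyregular functions of finite words were introduced by Bojańczyk [Boj18] and characterised by interpretations in [BKL19]. Their equivalence problem is stated as open in [BFS26]. Padding inputs and outputs with $\#^\omega$ makes it a special case of Theorem 1.2. Equivalence was known to be decidable for unary outputs [Dou21] and for regular functions of infinite words [AFT12]. Carton and Douéneau-Tabot [CD22] implement continuous rational functions by deterministic two-way transducers.

On a fixed periodic input, a polyregular function produces an automatic $\omega$-word in the sense of Bárány [Bár08]. Durand [Dur13] decided equality of morphic words under a primitivity hypothesis. Here the words have polynomial nested-loop descriptions, and equality is required for all inputs.

Our expressions generalise Lyndon's parametric words [Lyn60], in which loop bodies cannot depend on their counters. Studying such groups through non-Archimedean words and trees is an established idea; see [KMS13]. We also use the Magnus embedding, Dörge's divided-difference argument, the Mal'cev–Neumann–Taylor law [NT63] and Simon's theorem [Sim90]. Pumping along factorisation forests is a standard tool for polyregular functions [BKL19, CDL23].

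## 2. Interpretations, Programs and Types over $\omega$-Words

Functions $f:\Sigma^\omega\to\Gamma^\omega$ are partial. Continuity and uniform continuity refer to the prefix metric on the domain. A function is *computable* if a Turing machine reading $x\in\mathrm{dom}(f)$ writes $f(x)$ on a write-only tape. It is *uniformly computable* if, moreover, the length of input needed to produce $K$ letters has a computable bound independent of $x$.

**Definition 2.1.** A function $f:\Sigma^\omega\to\Gamma^\omega$ is *polyregular* if it is given by MSO formulas defining its domain, a set of tuples of input positions, a labelling of these tuples by $\Gamma$, and a linear order on them. On inputs in the domain the order must have type $\omega$, and $f(x)$ is the sequence of labels.

Finitely many copies of the input can be coded by extra coordinates, so regular functions are included.

A *program* has the form "for $x_1=1,2,\dots$ do $\Pi$". The body $\Pi$ is built from:

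- sequential composition;
- loops in which a variable runs through $1,\dots,x_1$, upwards or downwards;
- instructions "if $\varphi$ then write $a$", where $\varphi$ is an MSO formula on the whole input with the loop variables free.

An *output* is an instruction together with values of its variables that satisfy its test. Its *rank* is the number of earlier outputs.

**Lemma 2.2.** *Every polyregular function is computed on its domain by a program, which can be constructed.*

*Proof.* The *stage* of a tuple is the largest coordinate occurring in it or in an earlier tuple. The tuples of stage $p$ form a finite factor of the output. For each MSO type of sufficiently high rank of the suffix after $p$, this factor is an MSO interpretation of the prefix of length $p$.

By the main theorem of [BKL19], whose proof is effective, interpretations of finite words of length at least two are computed by for-programs. These are nested loops over positions with Boolean variables. The values of those variables are MSO-definable from the loop variables, so they can be replaced by tests. Run the appropriate for-program for $x_1=p$, selecting it by a test on the suffix. The first stage has finitely many possible values and is handled by tests alone. ∎

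**Types.** Fix the programs under consideration. Let $k\ge1$ bound their nesting depth, including the outer loop. Let $q$ bound the quantifier rank of their tests and domain sentences. A *marking* of a word assigns positions to some of the variables $x_1,\dots,x_k$.

The *type* of a nonempty finite word is its MSO type of rank $q+k$. It determines which rank-$q$ types its markings realise. Types form a computable finite semigroup $M$, and they determine the MSO types of infinite products. For each idempotent $e\in M$, words of type $e$ are called *$e$-words*, and we fix one such word $z_e$. We will use the following consequence twice.

**Relocation.** In a product of $e$-words, the marks can be moved to other factors without changing the rank-$q$ type. It suffices to preserve the order of the marked factors and which gaps before, between and after them are empty.

## 3. Continuity versus Equivalence

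**Lemma 3.1.** *Let $x=u\,c_1\cdots c_n\,w\,d_1d_2\cdots\in\mathrm{dom}(f)$, where the $c_j$ are $e$-words and the $d_j$ are $e'$-words. Put $K'=(k+1)(K+2)$. None of the first $K$ outputs has a position in a factor $c_j$ with $K'<j\le n-K'$, or in a factor $d_j$ with $j>K'$.*

*Proof.* Otherwise some group of marked factors has more than $K$ unmarked factors of the same zone on each side. Relocating the group by $1,\dots,K$ places in either direction gives outputs of the same instruction. The outermost loop whose variable moves decides their order. So one of the two directions gives $K$ earlier outputs. ∎

For $n>2K'$, the first $K$ letters therefore do not change when those factors are replaced by others of the same types, or when the number of middle factors changes. In particular
$$L_{e,e'}(u,w)=\lim_n f(u\,z_e^{\,n}\,w\,z_{e'}^{\,\omega})$$
exists whenever $u z_e w z_{e'}^\omega\in\mathrm{dom}(f)$.

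**Proposition 3.2.** *The function $f$ is continuous if and only if $L_{e,e'}(u,w)=f(uz_e^\omega)$ whenever both sides are defined. It is uniformly continuous if and only if $L_{e,e'}(u,w)=L_{e,e''}(u,w')$ whenever both sides are defined. All these expressions are effectively polyregular functions of $u\#w\#w'\#^\omega$.*

*Proof.* The conditions are clearly necessary. If $f$ is not uniformly continuous, compactness gives two sequences in the domain with a common limit $x$, whose images begin with distinct words $p,p'$ of the same length. If $f$ is not continuous, the second sequence can be taken constant.

Beginning with $p$, or with $p'$, is an MSO property of the input. Use types of rank at least $q+k$ that decide these properties. By Ramsey's theorem $x=uc_1c_2\cdots$, where all $c_j$ have the same idempotent type. Put $v=c_1$. Some member of the first sequence begins with $uv$, and has the type of a word $uvwz^\omega$ with $z$ idempotent. Hence $f(uv^nwz^\omega)$ begins with $p$ for every $n\ge1$. The same holds for $p'$, and $uv^\omega$ has the type of $x$. By Lemma 3.1, we may replace the middle copies of $v$ and the distant tail factors by the fixed representatives of their types. This violates the stated condition.

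To define $L_{e,e'}$, consider the labelled order
$$u\,(z_ez_e\cdots)(\cdots z_ez_e)\,w\,z_{e'}^\omega .$$
Its positions can be coded in finitely many copies of $u\#w\#w'\#^\omega$. Each tuple has a counterpart in $uz_e^nwz_{e'}^\omega$ for large $n$. The tests on this counterpart are eventually constant, and their values are MSO-definable from the code by composing types. Order the resulting outputs as the program does, and keep those with finitely many predecessors. This is again an MSO condition, and by Lemma 3.1 the retained outputs spell $L_{e,e'}(u,w)$. The case of $f(uz_e^\omega)$ is simpler. ∎

In [DFKL22, Section 3], an effectively regularity-preserving function is shown to be (uniformly) computable exactly when it is (uniformly) continuous, and the machine is constructed. That proof uses only automata for $\mathrm{dom}(f)$ and for the sets $f^{-1}(p\Gamma^\omega)$. These sets are effectively MSO-definable here. Thus Theorem 1.1 follows from Theorem 1.2.

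## 4. Loop Expressions over the Free Group

Let $\mathbb F$ be the free group on $\Gamma$. An *expression* is built from letters and their inverses by products and loops $[H]_\alpha^\beta$. A loop binds a counter in its body $H$. Its bounds are integer polynomials in the free variables and the enclosing counters. Its value is $H(\alpha)\cdots H(\beta-1)$ if $\alpha\le\beta$, and the inverse of $[H]_\beta^\alpha$ otherwise. The *depth* of an expression is the nesting depth of its loops.

**Theorem 4.1.** *It is decidable whether an expression equals $1$ for all integer values of its variables.*

### 4.1. Polynomial dependence and non-standard words

**Lemma 4.2.** *The integer points at which an expression equals $1$ are the common zeros of finitely many polynomials.*

*Proof.* Use the Magnus embedding $a\mapsto1+a$ of $\mathbb F$ into non-commutative power series. We claim that every coefficient of an expression is a polynomial in its variables. For $X(t)=[H]_0^t$ we have
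$$X(t+1)-X(t)=X(t)(H(t)-1).$$
Each coefficient of $X$ is therefore obtained by summation from coefficients of shorter monomials and coefficients of $H$. The claim follows by induction, and Hilbert's basis theorem concludes. ∎

We work in a $(2^{\aleph_0})^+$-saturated elementary extension, with integers ${}^*\mathbb Z$ and free group ${}^*\mathbb F$. Expressions themselves are always standard. An integer is *finite* if it is standard, and an interval is *infinite* if its length is not finite. The *residue* of an integer is the family of its residues modulo standard integers. We write $t\equiv0$ when all of them vanish.

A *ring* means a countable subring $S$ of ${}^*\mathbb Z$. Its closure under Euclidean division by standard positive integers is written $\overline S$. If $S=\overline S$, then $\overline{S[t]}$ is the union of the rings $S[\lfloor t/Q\rfloor]$ for standard $Q$. An integer is *generic* over $S$ if it is transcendental over $S$. By saturation, every infinite interval contains an infinite interval of generic integers.

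An *$S$-word* is the value of an expression at a tuple from $S$. Lemma 4.2 gives two principles.

- **(P1)** Identities between $S$-words survive ring homomorphisms $S\to{}^*\mathbb Z$. In particular, an identity true at a generic value of a variable is true at all its values.
- **(P2)** An identity true at infinitely many values of one variable is true at all its values.

Let $G_d$ be the group of all values of expressions of depth at most $d$, so $G_0=\mathbb F$. The *level* of a word is the least $d$ such that it lies in $G_d$. The path spelled by an expression covers the geodesic between its ends, and each of its vertices has no greater depth. Hence the cosets $xG_d$ are convex in the Cayley tree.

For $d\ge1$, write $x\sim_dy$ if $x^{-1}y\in G_{d-1}$, and let $T_d$ be the quotient of the tree. A *segment* is the image of a geodesic, and it is *proper* if it is not a point. Convexity gives the usual tree properties:

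- every path covers the segment between its ends;
- two segments issuing from a point either share a proper segment, and then leave in the *same direction*, or concatenate to a segment;
- geodesics joining the same two classes coincide outside these classes.

### 4.2. Lines

A *$d$-line over $S$* is a map $\ell(t)=g[H]_0^t$ on ${}^*\mathbb Z$, where $g$ is any word and the body $H$ has depth less than $d$ and parameters in $S$. Its image in $T_d$ is convex. We define *essential* lines and forms together, by induction on $d$.

A $1$-line is essential if its body is nontrivial and cyclically reduced.

A *$d$-form over $S$* is a product $Z_0A_1Z_1\cdots A_rZ_r$. Each $Z_j$ is an $S$-word of depth less than $d$. Each *block* $A_j$ is a loop with bounds in $S$, whose body is that of an essential $d$-line over $S$. When the form is read from a vertex, each block runs along a line. Two consecutive blocks are *linked* if the images of their lines in $T_d$ share a proper segment. A *run* is a maximal sequence of linked blocks. It is *closed* if its ends coincide in $T_d$. The form is *reduced* if no run is closed.

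For $d\ge2$, a $d$-line over $S$ is essential if the following holds for generic $t$. Its body $H(t)$ is a reduced $(d-1)$-form over $S[t]$ with at least one block, and the last block of $H(t)$ is not linked to the first block of $H(t+1)$.

A *$d$-arc* is a proper segment of $T_d$ contained in the image of an essential $d$-line. A *corner* of a segment is an interior point that is not interior to any arc contained in that segment.

Two $d$-lines over $S$ are *parallel at $(a,b)$* if there are standard $p,p'\ne0$ and an expression $C(t,t')$ over $S$, of depth less than $d$, such that
$$\ell(a+pu)\,C(a+pu,\,b+p'u)=\ell'(b+p'u)\quad\text{for all }u.\tag{$*$}$$
Finite changes of $a$ and $b$ can be absorbed into $C$. Parallel lines have the same image.

**Proposition 4.3.** *Let $d\ge1$, and let $\ell,\ell'$ be essential $d$-lines over $S$.*

1. *Finitely many integers, algebraic over $S$, cut ${}^*\mathbb Z$ into intervals on which $\ell$ is* monotone: *its points lie in order along a geodesic of $T_d$, and $\ell(s)\sim_d\ell(t)$ only if $s-t$ is finite.*
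2. *If the images share a proper segment and $\ell(a)\sim_d\ell'(b)$, the lines are parallel at $(a,b)$. If they leave this point in the same direction when their parameters move in given senses, then $p,p'$ can be given the corresponding signs.*
3. *For an arbitrary $d$-line $\ell_0$ over $S$, there are a standard $Q\ge1$ and an expression $C$ over $\overline S$, of depth less than $d$, such that $u\mapsto\ell_0(Qu)C(u)$ is constant or is an essential line over $\overline S$.*
4. *Injective ring homomorphisms preserve essentiality.*

We first derive the consequences needed in the induction.

**Corollary 4.4.**

- (a) *Every $d$-form over $S$ can be reduced over $S$. Every $S$-word in $G_d$ equals a reduced $d$-form over $\overline S$.*
- (b) *The segments spanned by the runs of a reduced form concatenate to a segment. Its corners are exactly the junctions of the runs.*
- (c) *Injective homomorphisms preserve and reflect links and closed runs. When $S=\overline S$, they therefore preserve the level of an $S$-word and its number of corners.*

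*Proof.* By (2), the lines of a run have the same image, and a closed run is an $S$-word of depth less than $d$. Closed runs can thus be removed one at a time. By (3), every expression of depth $d$ equals a form.

Consecutive runs cannot share a proper segment, and no arc can straddle their junction, since their lines would then have the same image. This proves (b). In particular, a word of depth $d'>d$ lying in $G_d$ has a reduced $d'$-form without blocks, so its depth can be lowered. This completes (a). Links and closed runs are characterised by identities over $S$, so (c) follows from (P1) and (4). ∎

*Proof of Proposition 4.3.* For $d=1$, essential lines are periodic geodesics and (3) is cyclic reduction. If two such geodesics share an infinite part, a shift by $|H||H'|$ letters preserves both, which gives $(*)$ with constant $C$.

Let $d\ge2$. We use the proposition, and the corollary for words of depth less than $d$. Part (c) gives (4), and shows that essentiality does not depend on the chosen generic $t$.

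**(1)** Let $\tilde\ell(t)$ be the median of $\ell(t-1),\ell(t),\ell(t+1)$. It satisfies $\tilde\ell(t)\sim_d\ell(t)$. For generic $t$, the points $\ell(t+c)$ with $c$ finite are distinct corners in order along a geodesic of $T_{d-1}$. Consequently
$$\tilde\ell(t)\in[\tilde\ell(t-1),\tilde\ell(t+1)]\quad\text{and}\quad\tilde\ell(t)\ne\tilde\ell(t+1).$$
The set of $t$ where this fails is internal and consists of algebraic integers over $S$. It is countable, hence finite. Between these exceptions the vertices $\tilde\ell(t)$ lie in order on a geodesic. An infinite interval of parameters contributes infinitely many corners, whereas a word of $G_{d-1}$ has finitely many. This proves monotonicity.

**(2)** First suppose that $\ell,\ell'$ are monotone on intervals starting at $a,b$ and having the same proper image. Choose an infinite interval $I$ of generic parameters of $\ell$ whose image lies inside that of an interval of generic parameters of $\ell'$. There, the two lines follow a common geodesic.

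For $t\in I$, the corner $\ell(t)$ of $T_{d-1}$ is the beginning of the $r$-th run of some $H'(t')$. Apply (2) at level $d-1$ to the two lines leaving this corner along the common geodesic. We obtain
$$\ell(t)\,Y(t,t')=\ell'(t')\,H'_{<r}(t').$$
Here $Y$ is an expression over $S$ of depth less than $d-1$, and $H'_{<r}$ is the part of $H'$ before that run. By saturation, finitely many pairs $(r,Y)$ serve for all $t\in I$.

Let $H,H'$ have $h,h'$ runs, and fix such a triple $(t,t',r)$ with $t$ in the middle of $I$. Counting corners shows that $t+h'u$ corresponds to $(t'\pm hu,r)$ for every finite $u$. One $Y$ serves for infinitely many $u$, hence for all $u$ by (P2). Both parametrisations are injective up to finite errors on the original intervals. They therefore reach $a$ and $b$ together, and $(*)$ follows with the required signs.

For the general case, call two pointed lines *weakly parallel* if $\ell(a+pu)\sim_d\ell'(b+p'u)$ for all $u$, for some standard $p,p'\neq0$. This is an equivalence relation, and by the first case it implies parallelism. By (1), a shared proper segment yields a shared segment of two monotone pieces. Thus $(\ell',b)$ is weakly parallel to some $(\ell,a')$, and $\ell(a')\sim_d\ell(a)$.

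The line $\ell$ visits this point finitely often, up to finite changes of parameter. Between consecutive visits it avoids the point, so it leaves and returns in the same direction. The first case makes consecutive visits weakly parallel. Transitivity concludes.

**(3)** Assume $S=\overline S$. For generic $t$, induction writes $H(t)$ as a $(d-1)$-form over some $S[\lfloor t/Q\rfloor]$. By (P1) and (4), this works for all generic $t$ in the same class modulo $Q$. The space of residues is compact, so one modulus works for all classes. After grouping iterations, we may assume that $H(t)$ is a form over $S[t]$.

Multiplying $\ell_0(t)$ by an initial part of this form rotates the body. Among the forms obtained by rotations and reductions, choose one with the fewest blocks. If it has no block, the line is given by an expression of depth less than $d$, and we are in the constant case. If two cyclically consecutive blocks are unlinked, rotate their junction to the end. The line is then essential.

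Otherwise all blocks of $H(t)H(t+1)\cdots$ are linked. Let $\ell_t$ be the $(d-1)$-line of the first block of $H(t)$, read from $\ell_0(t)$. Composing parallelisms gives $\rho\in\mathbb Q\setminus\{0\}$ and $\delta\in\mathbb Q\otimes S[t]$ such that, for generic $t$,
$$\ell_t(x)\sim_{d-1}\ell_{t+1}(x')\quad\text{whenever }x'-\rho x-\delta(t)\text{ is finite}.$$
The recurrence $x(t+1)=\rho x(t)+\delta(t)$ has a polynomial solution over $\mathbb Q\otimes S$. Choose $Q$ so that $y(u)=\lfloor x(Qu)\rfloor$ belongs to $S[u]$.

By (2) at level $d-1$, the vertices $\ell_{Qu}(y(u))$ and $\ell_{Qu+Q}(y(u+1))$ differ by an $S[u]$-word of depth less than $d-1$. By (P1) this holds for all $u$. Multiplying these differences expresses $\ell_0(0)^{-1}\ell_0(Qu)$ with depth less than $d$. This is again the constant case. ∎

### 4.3. Deciding identities

*Proof of Theorem 4.1.* We use induction on the depth $d$; depth $0$ is free reduction. Non-identities can be enumerated, so it suffices to enumerate identities. By Lemma 4.2, we may first replace every variable by a fixed multiple of it. We then search for a reduction to $1$ by the following sound moves, which can be checked by induction.

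1. Replace a factor of depth less than $d$ by an identically equal one of depth less than $d$.
2. Split a loop, merge adjacent loops with the same body and matching bounds, unfold a loop of constant length, or erase a loop with empty body.
3. Suppose that
$$[H]_{a+pu}^{a+pu+p}\,C(u+1)=C(u)\,[H']_{b+p'u}^{b+p'u+p'}$$
is, after unfolding, an identity of depth less than $d$. Then use its telescoped form
$$[H]_{a+p\alpha}^{a+p\beta}\,C(\beta)=C(\alpha)\,[H']_{b+p'\alpha}^{b+p'\beta}$$
to replace either loop by the other.

For completeness, evaluate the expression at algebraically independent integers $x\equiv0$, and put $S=\overline{\mathbb Z[x]}$. By (P1), identities over $S$ are identities in the suitably rescaled variables. Proposition 4.3(3) turns the expression into a form by these moves. Proposition 4.3(2) merges each run into a single block.

Consider a closed block $[H]_\alpha^\beta$. If $\beta-\alpha$ is finite, unfold it. Otherwise its line is parallel to itself at $(\alpha,\beta)$, say
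$$\ell(\alpha+pu)C(u)=\ell(\beta+p'u).$$
We have $p\ne p'$, since otherwise $\ell$ would have an infinite period in $T_d$, contrary to (1). Choose $u\in S$ such that $\alpha+pu-\beta-p'u$ is finite. Split the block at these two values. Its middle part unfolds to $C(u)$, and move 3 reduces the whole block to $C(0)$.

We reach a reduced form. Its value is $1$, so it has no blocks, and move 1 finishes. ∎

### 4.4. Medians

A ring is *closed* if it contains every element of ${}^*\mathbb Z$ algebraic over it.

**Lemma 4.5.** *Let $S$ be closed.*

- (a) *The median of three $S$-words is an $S$-word. Every order-preserving isomorphism $\phi$ from $S$ onto a closed ring commutes with medians.*
- (b) *If $v,y$ are $S$-words and $w\in[v,y]\cap vG_m$, then $[w,y]\cap vG_m$ contains an $S$-word.*

*Proof.* The cutting points in Proposition 4.3(1) belong to $S$. We can therefore split the blocks of a form so that they, and their images under $\phi$, are monotone. Unfold blocks of finite length.

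If two consecutive blocks backtrack, $(*)$ cancels the shorter against the longer. Backtracking is characterised by an identity with prescribed signs, and lengths are compared in $S$. Hence $\phi$ commutes with this procedure. It ends with a *taut* form, whose blocks follow its segment without backtracking.

For (a), use induction on the least $d$ such that $x,y,z$ lie in one coset of $G_d$. The case $d=0$ is clear. Concatenate taut $d$-forms from $x$ to $y$ and from $y$ to $z$, and cancel at the junction. This gives an $S$-word $v$ in the $T_d$-class of the median.

If $x\not\sim_dv$, take a taut form from $v$ to $x$, and let $x_c$ be the vertex after $c$ iterations of its first block. Otherwise put $x_c=x$. Define $y_c,z_c$ likewise. For all sufficiently small infinite $c$, the directions at $v$ are unchanged, so $x_c,y_c,z_c$ have the same median as $x,y,z$. This property of $c$ is internal, so it holds for all large finite $c$. The same argument applies after $\phi$. For finite $c$ the three words lie in $vG_{d-1}$, and induction applies.

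For (b), suppose that $v^{-1}y$ has level $d>m$. The same argument gives a finite $c$ with $w\in[v,y_c]$, and $v^{-1}y_c$ has smaller level. Repeating, we obtain an $S$-word $y'\in vG_m$ with $w\in[v,y']$. Take the median of $v,y,y'$. ∎

An integer is *huge* over $S$ if it exceeds the values of all standard functions on tuples from $S$. A huge $t$ is *pure* if $\overline{S[t]}$ is closed.

**Lemma 4.6.** *If $S$ is closed, every infinite interval of huge integers contains a pure integer of any prescribed residue.*

*Proof.* Fix a nonzero $R\in S[X,Y]$ of degree $\delta$. For huge $X$, its real roots form at most $\delta$ smooth branches. By Puiseux expansion, their derivatives of order $\delta+1$ are infinitesimal.

Consider the integer points of one branch over an interval of finite length. Their divided differences of order $\delta+1$ are infinitesimal rationals with standard denominators, so they vanish. If there are more than $\delta^2+\delta$ such points, they lie on the graph of a polynomial $p$ of degree at most $\delta$, with standard denominators, such that $Y-p(X)$ divides $R$. The coefficients of $p$ are then algebraic over $S$, and lie in $\mathbb Q\otimes S$.

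So the number of $t$ in the interval for which $R(t,\cdot)$ has an integer root not given by such a factor is bounded in terms of $\delta$ alone. We can thus avoid these $t$ for finitely many $R$ while imposing a congruence. Saturation concludes. ∎

## 5. A Characterisation of Equal Infinite Outputs

An expression is *positive* if it is built from letters, products and loops $\prod_{s+s'=x-1}H$. Here $x$ is a variable in scope, $s,s'\ge0$ are new variables, and $s$ increases. Variables range over natural numbers. A *scheme* is an infinite product
$$U(n)=E(n)\prod_{i\ge0}F(n,i),\qquad n=(n_1,\dots,n_r),$$
where $E,F$ are positive and $F$ contains a letter. Write $U_i(n)$ for its prefix with $i$ iterations.

A loop is *large* if its length $x$ is $i$ or was introduced by a large loop. Let $D_U-1$ be the greatest number of large loops around a letter of $F$. Then $|U_i(n)|$ is a polynomial of degree $D_U$ in $i$. Denote its leading coefficient by $\lambda_U(n)$.

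Throughout this section, $U,V$ are schemes such that $\lambda_U\lambda_V$ has no zero on $[k,\infty)^r$. Let $\Omega$ be the connected component of $\{\lambda_U\lambda_V\ne0\}\subseteq\mathbb R^r$ containing that set.

### 5.1. Certificates

The two schemes may advance at unrelated speeds. A certificate compares both with a third family $P(t)$.

Consider an expression all of whose loops have the form $[H]_0^\beta$. Give weight $1$ to $i$ and weight $0$ to its other free variables. Give each counter the weighted degree of its bound $\beta$. The *weight* of the expression is the largest sum of the weights of the counters around a letter. An expression of weight $h$ has length at most $i^h$ times a polynomial in the other variables, for $i\ge1$.

A *certificate* for a congruence class $n=Qn'+n_0$ consists of an expression $P(n',t)$ and, for each $W\in\{U,V\}$, an identity
$$P\big(n',\,N_W(n',i)+s\big)=W_{Q_Wi}(n)\;C_W(n',i,s),$$
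subject to the following conditions:

- $Q_W\ge1$ is an integer, and $C_W$ has weight less than $D_W$;
- $N_W$ is an integer polynomial of positive degree in $i$;
- its leading coefficient in $i$, viewed in $\mathbb Q[n]$, divides $\lambda_W$ and is positive at $(k,\dots,k)$.

By Theorem 4.1, certificates can be recognised.

**Proposition 5.1.** *A certificate implies $U(n)=V(n)$ for every $n\in\mathbb N^r\cap\Omega$ in its class.*

*Proof.* The leading coefficient of $N_W$ has no zero on $\Omega$, so it is positive at $n$. Take $i$ infinite. By Lemma 4.6 over $\mathbb Z$, there is $s\geq 0$ with all its standard powers below $i$ such that $t_W=N_W(n',i)+s$ is pure and $t_W\equiv0$.

The length of $C_W$ is then infinitesimal relative to $|W_{Q_Wi}(n)|$. So the standard vertices of $[1,P(n',t_W)]$ are exactly the finite prefixes of $W(n)$. The map $t_U\mapsto t_V$ is an order-preserving isomorphism of closed rings. By Lemma 4.5(a), the two sets of prefixes coincide. ∎

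**Proposition 5.2.** *If $U(n)=V(n)$ whenever all coordinates of $n$ are sufficiently large, then finitely many certificates cover all of $\mathbb N^r$.*

The proof finds points of the output that are located in a simple way in both schemes. It relies on the following description of a loop.

**Lemma 5.3.** *Consider a positive loop with parameters in $S$, infinitely many iterations and nonempty value. There is $m\ge1$, its* order, *with the following property. Between any two counter values $s<s'$ that are algebraically independent over $S$ and satisfy $s,s'\equiv0$, the loop has level $m$ and spans an $m$-arc. Moreover:*

- (a) *No infinite interval of iterations lies in $G_{m-1}$. All iterations but finitely many form a word of $G_m$.*
- (b) *A vertex in an iteration infinitely far from both ends is interior to an $m$-arc of the loop.*

*Proof.* By Corollary 4.4(c), the level and number of corners do not depend on the pair $(s,s')$. The length is a nonconstant polynomial, so $m\ge1$. There are finitely many corners, so some smaller pair spans none. Hence no pair does.

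Every infinite interval contains such a pair. Conversely, (P1) specialises the identity expressing membership in $G_m$ to values at finite distance from the two ends. This gives (a). For (b), choose $s,s'$ on either side of the iteration, infinitely far from it. ∎

Say that a counter is *at a border* if it is at finite distance from an end of its range. Part (a) and induction on depth give the following observation:

> If a positive expression has value outside $G_{j-1}$, then by fixing some nested counters at borders one reaches a loop of order at least $j$.

### 5.2. Proof of Proposition 5.2

By compactness, it suffices to find a certificate covering any prescribed residue of $n$. Choose $n_1,\dots,n_r$ with this residue, followed by $i_0,i_1\equiv0$, each pure over the ring built from the preceding ones. Let $S=\overline{\mathbb Z[n,i_0,i_1]}$, which is closed. By transfer, $U(n)$ and $V(n)$ are the same ray $\xi$. From now on, "huge" and "pure" refer to $S$.

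**Step 1: a line containing the ray.** Let $j$ be the order of the outer loop of $U$. The arc from $U_{i_0}$ to $U_{i_1}$ lies on an essential $j$-line $\ell$ whose vertices at parameters in $S$ are $S$-words. Every longer stretch from $U_{i_0}$ to a generic $U_i$ with $i\equiv0$ is also an arc. So the whole of $\xi$ beyond $U_{i_0}$ lies in the image of $\ell$.

*Claim.* Let $S\subseteq S_1=\overline{S_1}$, and let $x$ be an $S_1$-word on this part of $\xi$. If $\ell(\tau)\sim_jx$, then $\tau\in S_1$.

A reduced form from $U_{i_0}$ to $x$ has at most one run. Following its parallelisms gives some $\tau_1\in S_1$ with $\ell(\tau_1)\sim_jx$. Now $\ell$ is parallel to itself at $(\tau_1,\tau)$. In $(*)$, choose $u\in S_1$ such that $a=\tau_1+pu$ is finite. Then $b=\tau+p'u$ satisfies the identity $\ell(a)C(a,b)=\ell(b)$ over $S$. By monotonicity this cannot hold for all $b$. So $b$ is algebraic over $S$, hence belongs to $S$, and the claim follows.

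By the claim and (P1), the parameter of $U_i$ on $\ell$ is a nonconstant polynomial in $i$ on some congruence class. Reverse $\ell$ if necessary so that this polynomial tends to $+\infty$. The line is monotone on huge parameters. Thus $\xi$ passes, in $T_j$, through $\ell(t)$ for all huge $t$, in increasing order.

**Step 2: rigid vertices.** Call a vertex of $\xi$ *rigid* if it is not interior to an $m$-arc of $\xi$ for any $1\le m<j$. We construct an expression $P$ over $S$ and a standard $Q_0$ such that, for every pure $t\equiv0$, the vertex $P(t/Q_0)$ is rigid and $P(t/Q_0)\sim_j\ell(t)$.

Fix one such $t$ and put $S'=\overline{S[t]}$. Within the class of $\ell(t)$, the ray coincides with $[\ell(t/2),\ell(2t)]$. By Lemma 4.5(a), this part of the ray contains an $S'$-word. Choose one, $v$, for which the largest $m$ violating rigidity is as small as possible.

Suppose that such an $m$ exists. By minimality, every $S'$-word of $\xi\cap vG_m$ is interior to an $m$-arc of $\xi$. Let $y$ be such a word after $v$. Any corner of $[v,y]$ in $T_m$ would contain an $S'$-word, and hence, by taking a median, an $S'$-word on $\xi$. So there is no corner.

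By Lemma 4.5(b), every vertex of $\xi\cap vG_m$ after $v$ precedes some such $y$. All these vertices are therefore interior to arcs of a single $m$-line, and so lie on the path spelled by that line. This path is an internal subset of $vG_m$, and the successor of a vertex of $vG_m$ is again in $vG_m$. Internal induction puts the entire ray after $v$ in $vG_m$. This contradicts $m<j$.

Hence $v$ is rigid. Write it as $P(t/Q_0)$.

For another pure $t'\equiv0$, the isomorphism $t\mapsto t'$ sends $v$ to a vertex $v'$ of $\xi$ in the class of $\ell(t')$, by Lemma 4.5(a). Suppose that $v'$ is interior to an $m$-arc, with $m<j$. Lemma 4.5(b) gives $\overline{S[t']}$-words of $\xi\cap v'G_m$ on both sides of $v'$, such that $v'$ is an interior point, and not a corner, of the segment between them. Pulling back by Lemma 4.5(a) and Corollary 4.4 contradicts the rigidity of $v$.

**Step 3: locating a rigid vertex in a scheme.** Let $W\in\{U,V\}$. Its outer loop has order at least $j$, because it covers the far part of $\xi$. Consider only huge values of its counter $i$. Starting from this loop, proceed as follows.

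- If every iteration whose counter is generic over $S$ and the counters already chosen lies in $G_{j-1}$, stop.
- Otherwise fix a generic counter whose iteration is not in $G_{j-1}$. By the observation after Lemma 5.3, descend into a loop of order at least $j$, fixing intermediate counters at borders.

In the last loop, take an infinite interval of generic counter values. It spans a proper segment of $T_j$. By Lemma 4.6, its interior contains $\ell(t)$ for some pure $t\equiv0$. The vertex $P(t/Q_0)$ thus lies in an iteration with generic counter $c$.

This iteration is in $G_{j-1}$, so its inner loops have order less than $j$. By rigidity and Lemma 5.3(b), all inner counters at this vertex are at borders.

The vertex is therefore a prefix of $W$ specified by algebraically independent *free* counters $i,\dots,c$, with all other counters at fixed finite distances from their ends. Possibly $c=i$. By the claim of Step 1, $t\in\overline{S[i,\dots,c]}$. Write each parameter and free counter as a standard multiple of a new variable plus a remainder. By (P1), we get an identity
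$$P(N)=\text{the prefix of $W$ specified by these counters},\tag{$**$}$$
where $N$ is an integer polynomial in the new variables.

**Step 4: the shape of $N$.** Take signed lengths in $(**)$, counting inverse letters negatively. The signed length of $P(t)$ is a polynomial in $t$, say with leading term $\kappa t^h$. Give weight $1$ to $i$ and to the free counters of large loops, and weight $0$ to all other variables. The signed length of the right side is $\lambda_W(n)i^{D_W}$ plus terms of smaller weight.

Comparing terms of highest weight and using unique factorisation gives
$$N=N_0\,i^\nu+\text{terms of smaller weight},\qquad \nu\ge1,$$
where $N_0$ divides $\lambda_W$ in $\mathbb Q[n]$. At our chosen point, $N$ is huge and positive, the large counters are at most $i$, and the other variables are bounded by elements of $S$. Hence $N_0>0$ there. As $N_0$ has no zero on $[k,\infty)^r$, it is positive on that set.

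Advancing $c$ by a suitable finite step keeps the prefix in the same $T_j$-class. By monotonicity of $\ell$, it changes $N$ by a finite amount. So $N$ is affine in the variable of $c$, with a standard slope $\sigma_W$. This slope is positive because the last loop has order at least $j$.

**Step 5: the certificate.** Replace $P(t)$ by $P(\sigma_U\sigma_Vt)$. For both schemes, the value of $N$ at the chosen point is $\equiv0$. After refining the congruence classes, both identities therefore have integer polynomials $N$ with slope $1$ in the last variable.

Set to zero the variables of $i_0,i_1$ and of all free counters other than $i$ and $c$. If $c\ne i$, call its variable $s$. If $c=i$, substitute $i+s$ for its variable.

The right side of $(**)$ becomes $W_{Q_Wi}C_W$. The expression $C_W$ consists of a partial iteration, preceded by a number of whole iterations that does not depend on $i$. Each of its letters lies under at most $D_W-1$ counters of weight $1$, and all other counters have weight $0$. Step 4 supplies the conditions on $N_W$. This is a certificate. ∎

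**Corollary 5.4.**

- (a) *One can semi-decide whether $U(n)=V(n)$ for all $n\in\mathbb N^r\cap[k,\infty)^r$.*
- (b) *If $U$ and $V$ differ at a point of $\mathbb N^r\cap\Omega$, they differ at points all of whose coordinates are arbitrarily large.*

*Proof.* For (a), search for certificates covering all congruence classes. For (b), combine Propositions 5.2 and 5.1. ∎

## 6. Deciding Equivalence

Equality of domains is decidable, so let $f,g$ have the same domain. A *counterexample* is an input on which they differ.

If there is a counterexample, there is one of the form $wz^\omega$, with $z$ among the finitely many words $z_e$. Indeed, take a Ramsey factorisation starting beyond the stages that produce a mismatch, and replace its factors by their representative. It remains to control $w$.

### 6.1. Patterns

A *pattern* is a finite sequence of letters and *pumps* $y(\rho y)^n$. In a pump:

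- $y$ is a concatenation of $2^k$ patterns of the same idempotent type $e$;
- $\rho$ is empty or a pattern of type $e$;
- the variable $n$ does not occur in $y$ or $\rho$.

All instances of a pattern have the same type, including those where some variables are zero. Write $\#_\tau(u)$ for the number of markings of $u$ of rank-$q$ type $\tau$.

**Lemma 6.1.** *Let $w(n)z^\omega\in\mathrm{dom}(f)$, with $w$ a pattern. Then $f(w(n)z^\omega)$ is given, for all $n\in\mathbb N^r$, by a computable scheme $U$. Moreover,*
$$\lambda_U=\sum_\tau c_\tau\,\#_\tau(w(n)),$$
*where $\tau$ ranges over the types realised in $w$, and the constants $c_\tau\ge0$ are not all zero. Each of these counts is a polynomial of degree at most $k$ in each variable. It is positive at all points with coordinates in $\mathbb N\cup[k,\infty)$.*

*Proof.* Split the word $y$ of a pump into halves $y_1y_2$, so that the pump reads $y_1(y_2\rho y_1)^ny_2$. Underlining the factor containing a new mark, its positions are enumerated in order by
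$$\underline{y_1}\cdot y_2(\rho y_1y_2)^n,$$
then, for $s+s'=n-1$, by
$$y_1(y_2\rho y_1)^s\cdot\underline{y_2\rho y_1}\cdot y_2(\rho y_1y_2)^{s'},$$
and finally by
$$y_1(y_2\rho y_1)^n\cdot\underline{y_2}.$$
Recurse inside the underlined factor. The remaining pumps are unmarked, with $2^{k-1}$ in place of $2^k$. We can therefore repeat this for $k$ nested loops, in either direction. Each test is constant on the instances of the resulting marked pattern. This gives a positive expression.

For the outer loop put $y=z^{2^k}$. Treat $wy$ first. The iteration numbered $i$ then treats the next copy of $y$, preceded by $w\,y(y)^i$. This gives the scheme.

Classify outputs by the type $\tau$ of their marks in $w$. Then $|U_i(n)|$ is the sum of the $\#_\tau(w(n))$ multiplied by counts of markings of the tail. The latter are polynomials in $i$ for large $i$. The realised types do not depend on $n$, so taking leading coefficients gives the formula.

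Each $\#_\tau(w(n))$ is itself the length of a positive expression. It is therefore a nonnegative combination of products $\prod_j\binom{n_j}{a_j}$. We have $a_j\le k$, because $|w(n)|$ is affine in each variable. The constant term is $\#_\tau(w(0))>0$. The positivity assertion follows. ∎

Thus Section 5 applies to $f$ and $g$ on every pattern. To use Corollary 5.4(b) at a pump with exponent zero, we also need positivity on the real interval $[0,k]$.

**Lemma 6.2.** *Given $B$, one can compute $m_0(B)$ with the following property. Let $c_1,\dots,c_m,\rho$ be $e$-words of length at most $B$, with $m\ge m_0(B)$. In $\alpha c_1\cdots c_m\beta$, replace a factor $c_l$ by a pump $c_l(\rho c_l)^\nu$, where more than $k$ factors precede and follow $c_l$. Then every nonzero polynomial $\#_\tau$ is positive for all real $\nu\in[0,k]$.*

*Proof.* Counts in context are nonnegative combinations of counts in the list, so assume that $\alpha,\beta$ are empty. A *cluster* is a maximal sequence of consecutive marked factors. It is *free* if it contains neither end of the list. Let $p$ be the largest number of free clusters in a marking of type $\tau$ of any list of more than $k$ $e$-words. By relocation, there are at least $\binom{m-k-1}{p}$ markings of type $\tau$.

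For $\nu=0,\dots,k$, the markings avoiding the pump are in type-preserving bijection. In every other marking, a free cluster is confined to a bounded region. There are $O(m^{p-1})$ of those, and none if $p=0$, with a constant computable from $B$ and $k$.

The values at $0,\dots,k$ therefore agree up to a factor $1+O(1/m)$. The degree is at most $k$, so interpolation gives positivity for large $m$. ∎

**Lemma 6.3.** *Let $\alpha u(n)\beta z^\omega$ be a counterexample, with all $n_j\ge k$. Insert pumps with new variables $\nu_1,\dots,\nu_p$ at distinct factors of $u$. Suppose that these insertions satisfy the hypotheses of Lemma 6.2, with a common $B$, at some value $n'$ of the old variables with all $n'_j\ge k$. Then the new pattern has counterexamples with all variables arbitrarily large.*

*Proof.* Move from $(n,0)$ to $(n',0)$ using Lemma 6.1. Then raise the $\nu_j$ to $k$, one at a time, using Lemma 6.2. All counts remain positive along this path, so $(n,0)\in\Omega$. Apply Corollary 5.4(b). ∎

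### 6.2. Replacements that preserve ranks

A set of words is *bounded* if it is the set of instances, with all variables at least $k$, of finitely many patterns. Bounded sets are effectively closed under union and concatenation. If a bounded set consists of $e$-words, the set of their positive powers is also bounded: write a large power of $u$ as $u^a\,y(y)^n$, with $y=u^{2^k}$ and $a<2^k$.

Let $\mathcal A$ be the $\mathbb Z$-algebra spanned by rank-$q$ types of marked words. Multiplication is concatenation, and gives zero if a variable is repeated. The map
$$\mu(u)=\sum_\tau\#_\tau(u)\,\tau$$
is multiplicative. Suppose that a factor of the input contains no position of a given output. Then the rank of that output depends on this factor only through its image under $\mu$. Indeed, earlier outputs can be counted according to the type of their marks in the factor.

Fix $e$ and put $\mathsf z=z_e^{2^k}$. A *brick* is a word $\mathsf z u\mathsf z$ with $u$ an $e$-word. Products of bricks are bricks.

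**Lemma 6.4.** *One can compute a bounded set $\mathcal B$ of bricks such that every brick $c$ satisfies $\mu(cb)=\mu(b')$ for some $b,b'\in\mathcal B$.*

*Proof.* The types with at least one mark span an ideal $J$ with $J^{k+1}=0$. Modulo $J$, all $e$-words have the same idempotent image. Lift it to an idempotent $\varepsilon$ that is a polynomial in $\mu(z_e)$. Then $\mu(z_e)(1-\varepsilon)\in J$, so $\mu(\mathsf z)=\varepsilon\mu(\mathsf z)\varepsilon$.

Bricks therefore map into $\varepsilon+\varepsilon J\varepsilon$. This is a finitely generated torsion-free nilpotent group of class at most $k$. Let $\mathcal H$ be the subgroup that their images generate.

We can find finitely many bricks $b_1,\dots,b_l$ generating $\mathcal H$, by enumerating candidates. To test a candidate set, compute a Mal'cev basis of its subgroup. Membership in that subgroup is then a finite conjunction of polynomial equations and congruences on coordinates. A polynomial in the coordinates of $\mu(\mathsf zu\mathsf z)$ is a rational series in $u$. Its vanishing on the regular set of $e$-words is decidable, both exactly and modulo an integer.

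Every element of $\mathcal H$ is a product of a computably bounded number of integer powers of these generators. This follows by induction on the class. The last nontrivial term of the lower central series is generated by finitely many iterated commutators of the generators. A power of such a commutator is obtained by raising its first entry to that power.

Finally, put $u_0=x$, $v_0=y$, $u_{j+1}=u_jv_j$ and $v_{j+1}=v_ju_j$. Groups of class at most $k$ satisfy $u_k=v_k$ [NT63]. These words begin with $x$ and $y$ respectively, so $x^{-1}y$ is a fixed positive word times the inverse of another. Use this to move all negative powers to the right. We obtain
$$\mu(c)=\mu(b')\mu(b)^{-1},$$
where $b,b'$ are nonempty products of a computably bounded number of positive powers of the $b_j$. Such products form a bounded set. ∎

### 6.3. A finite family of tests

**Proposition 6.5.** *One can compute a bounded set $\mathcal T$ such that, if $f\ne g$, there is a counterexample $wz_e^\omega$ with $w\in\mathcal T$.*

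*Proof.* By Simon's theorem [Sim90], every nonempty word has a factorisation tree of height at most $3|M|$. Its leaves are letters. Each inner node either has two children, or has children that all have the same idempotent type.

By induction on $h$, we compute a bounded set $\mathcal T_h$ with the following property. In any counterexample $\alpha u\beta z^\omega$, a factor $u$ of height at most $h$ can be replaced by a word of $\mathcal T_h$ of the same type, so that the result is still a counterexample.

Letters and binary nodes are immediate. At an idempotent node, replace the children one at a time. We get a list $u_1\cdots u_m$ of $e$-words from $\mathcal T_{h-1}$, each with its own variables. Lists below a computable length need no treatment. We shorten the others in two stages.

**Forming bricks.** Write the list as $a\,y_1\cdots y_p\,a'$. Each $y_j$ consists of $2^k$ members of the list, and each of $a,a'$ consists of between $k+1$ and $k+2^k$ members. Replace every $y_j$ by a pump $y_j(\mathsf z\mathsf zy_j)^{\nu_j}$.

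When all old variables equal $k$, the factors have computably bounded length. For a sufficiently long list, Lemma 6.3 therefore gives a counterexample with all variables large. Lowering the names of the new exponents by one, the list becomes
$$a\,y_1\mathsf z\;\cdot\;c_1\cdots c_{p-1}\;\cdot\;\mathsf z\,y_p(\mathsf z\mathsf zy_p)^{\nu_p}a',\qquad c_j=\mathsf z\,y_j(\mathsf z\mathsf zy_j)^{\nu_j}y_{j+1}\,\mathsf z.$$
The two outer parts belong to bounded sets. So do the bricks $c_j$. Let $\mathcal C$ be a bounded set of bricks containing these, as well as all $b^\nu$ and $b'b^{\nu-1}$ with $b,b'\in\mathcal B$ and $\nu\ge1$.

**Removing bricks.** Suppose that the middle part has at least $(2k+1)(2k+2)$ bricks from $\mathcal C$. Freeze all variables except $\nu_p$. Choose $2k+1$ disjoint groups $d_j$ of $2k+2$ consecutive bricks. By Lemma 6.4, choose $b_j,b'_j\in\mathcal B$ with $\mu(d_jb_j)=\mu(b'_j)$.

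Replace each $d_j$ by $d_jb_j^{n_j}$. Since $b_j=\rho_j\mathsf z$ for an $e$-word $\rho_j$, this replaces the final $\mathsf z$ of $d_j$ by a pump. All factors now have fixed lengths, and increasing $\nu_p$ makes their number as large as needed. Lemma 6.3 gives a counterexample with $\nu_p\ge k$ and all $n_j\ge1$.

Take an output of $f$ and an output of $g$ with the same rank and different letters. Together they use at most $2k$ positions. So some factor $d_jb_j^{n_j}$ contains none of these positions. Replace it by $b'_jb_j^{n_j-1}$, which has the same type and the same image under $\mu$. Both outputs keep their letters and their ranks, so we still have a counterexample.

The other $2k$ groups have each gained one brick of $\mathcal C$, while this group has lost $2k+1$. The total has decreased. Repeating the operation leaves fewer than $(2k+1)(2k+2)$ bricks, so the list belongs to a computable bounded set. This defines $\mathcal T_h$. Take $\mathcal T=\mathcal T_{3|M|}$. ∎

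*Proof of Theorem 1.2.* Run two searches in parallel. The first enumerates ultimately periodic inputs in the domain and looks for a difference between their outputs.

The second considers each of the finitely many patterns of $\mathcal T$ and each tail $z_e^\omega$ for which the instances lie in the domain. It builds the two schemes of Lemma 6.1 and semi-decides their equality by Corollary 5.4(a). If $f=g$, all these tests succeed. Conversely, if they all succeed, then $f=g$ by Proposition 6.5. If $f\ne g$, the first search terminates. ∎

With Proposition 3.2, this also proves Theorem 1.1.

## 7. Conclusion

Computability and uniform computability are decidable for polyregular specifications over infinite words, although the mismatch problem used in the regular case is not. The algorithm enumerates certificates, and the non-standard arguments give no explicit bound on their size. Finding such a bound is a natural next step.

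The synthesised implementation is a general Turing machine. We do not know whether a deterministic pebble transducer without look-ahead always suffices. Continuity and equivalence can also be asked for the expregular functions of [CLO26], where the polynomial dependence of Lemma 4.2 is no longer available.
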